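\documentclass{amsart}
\usepackage{amsmath, amssymb}

\title{The twisted Stolz transfer and positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\swapnumbers
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{uthm}{Theorem}

\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\im}{im}
\newcommand{\MSpin}{\mathit{MSpin}}
\newcommand{\BSpin}{\mathit{BSpin}}
\newcommand{\Mhat}{\widehat{\MSpin}}
\newcommand{\Om}{\Omega^{\mathit{Spin}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Sp}{\mathcal S}
\newcommand{\HP}{\mathbb HP^2}
\newcommand{\half}{[\tfrac12]}

\begin{document}

\begin{abstract}
We prove Stolz' conjecture on almost spin manifolds: a closed, connected manifold of dimension at least five with spin universal cover admits a metric of positive scalar curvature if its fundamental class vanishes in the twisted connective real $K$-homology of its fundamental group. The main step is to show that the $\HP$-transfer into the fibre of the twisted Atiyah-Bott-Shapiro orientation has a section as a map of $2$-local parametrised spectra. This strengthens the twisted Anderson-Brown-Peterson splitting of Hebestreit and Joachim by realising all of its summands but the first through $\HP$-bundles. We also describe twisted periodic $K$-homology in terms of such bundles, and show that the splitting has no analogue at any odd prime.
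\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In dimensions five and above, the surgery theorem of Gromov-Lawson and Schoen-Yau \cite{GL,SY} turns the existence of a metric of positive scalar curvature on a closed manifold into a question about cobordism. The answer depends only on the class of the manifold in a cobordism group determined by its fundamental group and its first two Stiefel-Whitney classes. These groups are large, and one would like to pass to a smaller homology theory before computing anything. For spin manifolds this is achieved by the Atiyah-Bott-Shapiro orientation $\alpha$, which takes values in connective real $K$-homology.

\begin{uthm}[Stolz 1994, F\"uhring 2013]
A closed, connected spin manifold $M$ of dimension $n \geq 5$ with fundamental group $\pi$ admits a metric of positive scalar curvature if $\alpha[M] \in ko_n(B\pi)$ vanishes.
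\end{uthm}

Stolz \cite{St92,St94} proved this at the prime $2$. The part away from $2$ was first obtained in unpublished work of Jung, and a proof was published by F\"uhring \cite{Fu}. There is a parallel reduction to ordinary homology for manifolds whose universal cover is not spin, see \cite[Theorem 4.11]{RS} and \cite[Section 2.3]{HJ}.

This leaves the \emph{almost spin} manifolds, which have a spin universal cover but need not be spin or even orientable. Their first two normal Stiefel-Whitney classes are pulled back along $M \to B\pi$ from a map
\[u \colon B\pi \longrightarrow K = K(\Z/2,1) \times K(\Z/2,2),\]
and the relevant cobordism group is a twisted spin cobordism group $\Om_n(B\pi;u)$. Hebestreit and Joachim \cite{HJ} studied spectra $\MSpin_K$ and $ko_K$, parametrised by $K$, which represent twisted spin cobordism and twisted connective $K$-theory, together with a twisted orientation $\alpha_K \colon \MSpin_K \to ko_K$. Their goal was a conjecture of Stolz from 1995, namely that the theorem above remains true with $\alpha_K$ in place of $\alpha$ \cite[Conjecture 4.3.1]{HJ}. We prove this conjecture. Let $ko_n^+(B\pi;u)$ be the subgroup of classes represented by manifolds of positive scalar curvature.

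\begin{uthm}[\ref{main}]
Let $M$ be a closed, connected, smooth, almost spin manifold of dimension $n \geq 5$ with normal $1$-type $(\pi,u)$. Then $M$ admits a metric of positive scalar curvature if and only if $\alpha_K[M] \in ko_n^+(B\pi;u)$. In particular, it admits one if $\alpha_K[M] = 0$.
\end{uthm}

No assumption is made on $\pi$ or $u$. If $u$ comes from a vector bundle over $B\pi$, the twisted groups are untwisted groups of a Thom spectrum and Stolz' work applies directly. In general there is no such bundle, see Remark \ref{nonbundle}.

The main theorem of \cite{HJ} is a twisted Anderson-Brown-Peterson splitting. It says that $2$-locally $\MSpin_K$ is the sum of $ko_K$, of higher connective covers of twisted $K$-theory, and of Eilenberg-MacLane spectra. To reach the conjecture one needs to know that all summands except $ko_K$ consist of manifolds with positive scalar curvature. Together they make up the fibre $\Mhat_K$ of $\alpha_K$. Let $G = PSp(3)$ be the isometry group of $\HP$. Forming total spaces of $\HP$-bundles with structure group $G$ defines a transfer map $\hat t_K$ into this fibre.

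\begin{uthm}[\ref{split}, \ref{exact}]
After localisation at $2$ the twisted transfer
\[\hat t_K \colon \MSpin_K \wedge \Sigma^8 BG_+ \longrightarrow \Mhat_K\]
has a section as a map of parametrised spectra. Hence for every space $X$ and every twist $\zeta \colon X \to K$ the sequence
\[\Om_{n-8}(X \times BG;\zeta \circ \mathrm{pr}_1) \xrightarrow{\ T\ } \Om_n(X;\zeta) \xrightarrow{\ \alpha_K\ } ko_n(X;\zeta) \longrightarrow 0\]
is exact after localisation at $2$.
\end{uthm}

The untwisted transfer $\hat t$ has a $2$-local section by Stolz' theorem, but that section is only a map of spectra. A section which is linear over $\MSpin$ could simply be twisted, but none exists (Proposition \ref{nolinear}). Hebestreit and Joachim therefore set out to repeat Stolz' cohomological argument over $K$. They showed that $\hat t_K$ is split injective in mod $2$ cohomology over $H^*(K)$. They also showed that the natural way of upgrading this to a splitting over the twisted Steenrod algebra fails \cite[Proposition 7.2.1, Theorem 7.2.5]{HJ}, and they announced further work of Hebestreit and Stolz on the resulting obstructions. To our knowledge that work has not appeared, and these partial results are the closest earlier ones.

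Our argument is short and involves no computation with the Steenrod algebra. Every $\MSpin$-module $N$ has a twisted version $N_K$, and the Thom isomorphism identifies maps $\MSpin_K \to N_K$ with classes in $N^0(BO)$. Hebestreit and Joachim use instances of this to construct their splitting. The new observation is that $N^0(BO)$ is functorial in \emph{all} maps of spectra, so Stolz' section acts on it despite not being linear. Thus every map from $\MSpin_K$ to $\Mhat_K$ lifts $2$-locally through the transfer. By the twisted splitting $\Mhat_K$ is a $2$-local retract of $\MSpin_K$, so its identity lifts as well. Away from $2$ we reduce to F\"uhring's theorem for the homotopy fibre of the twist.

The same argument gives an integral description of the periodic theory, which Kreck and Stolz \cite{KS} found in the untwisted case. Let $b \in \Om_8$ be a class with $\hat A$-genus $1$.

\begin{uthm}[\ref{periodic}]
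For every $\zeta \colon X \to K$ the orientation $\alpha_K$ induces an isomorphism
\[\big(\Om_*(X;\zeta)/\im T\big)[b^{-1}] \cong KO_*(X;\zeta).\]
\end{uthm}

One might hope that the sequence in the second theorem is exact without localising, so that $\HP$-bundles alone would prove the conjecture. We show in Proposition \ref{odd} that exactness at $\Om_n(X;\zeta)$ fails at every odd prime.

Our results concern the existence of metrics and do not determine the subgroup $ko_n^+(B\pi;u)$, which is unknown in general even for $u = 0$. For that problem see the survey \cite{St22}, and for recent progress on the side of obstructions see \cite{MWXYZ}.

\subsection*{Organisation of the paper}
Section 2 sets up twisted spin cobordism and recalls its connection with scalar curvature. Section 3 contains the lifting argument, in the form of a general statement about module maps into $\Mhat$. In Section 4 we apply it to the transfer and prove Stolz' conjecture. Section 5 treats periodic $K$-theory and the Gromov-Lawson-Rosenberg conjecture. Section 6 shows that the splitting can be neither linear nor odd-primary.

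\section{Twisted spin cobordism and its relation to curvature}

This section fixes notation and contains nothing new. We treat parametrised spectra as local systems, following \cite{ABGHR,ABG}. A comparison with the model of May and Sigurdsson used in \cite{HJ} can be found in \cite{ABG}. All spaces have the homotopy type of cell complexes, and all constructions are derived.

\subsection{Parametrised spectra.}

Let $\Sp$ be the $\infty$-category of spectra. For a space $B$ put $\Sp_B = \mathrm{Fun}(B,\Sp)$, and write $[-,-]_B$ for homotopy classes of maps in $\Sp_B$. An ordinary spectrum is regarded as a constant object of $\Sp_B$. Equivalences, fibre sequences, smash products and localisations at sets of primes are all fibrewise.

For $f \colon A \to B$ the pullback $f^*$ has a left adjoint $f_!$. The fibre of $f_!E$ over a point is the colimit of $E$ over the corresponding homotopy fibre of $f$. The functor $f_!$ is compatible with base change along homotopy pullback squares, and satisfies the projection formula $f_!(E \wedge f^*F) \simeq f_!E \wedge F$. For the map to a point we write $\Theta$ instead of $f_!$. In particular
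\begin{equation}\label{const}
[Y,Z]_B \cong [B_+ \wedge Y, Z]
\end{equation}
for ordinary spectra $Y$ and $Z$. An object $E \in \Sp_B$ assigns to a map $\zeta \colon X \to B$ the twisted homology groups $\pi_*\Theta(\zeta^*E)$.

\subsection{Twisting $\MSpin$-modules.}

Let $w \colon BO \to K$ be the second Postnikov section. It is an infinite loop map for the Whitney sum and has fibre $\BSpin$. The first two Stiefel-Whitney classes identify the space $K$ with $K(\Z/2,1) \times K(\Z/2,2)$.

Let $S^\gamma \in \Sp_{BO}$ be the stable spherical fibration of the universal virtual bundle $\gamma$ of rank $0$. Its fibres are sphere spectra, so smashing with $S^\gamma$ is an autoequivalence of $\Sp_{BO}$. The twisted spin cobordism spectrum is the fibrewise Thom spectrum
\[\MSpin_K = w_! S^\gamma \in \Sp_K.\]
Its fibre over the base point is $\MSpin$. Whitney sum defines an action of $\BSpin$ on $BO$ over $K$, and on Thom spectra this makes $\MSpin_K$ a local system of $\MSpin$-modules. (Formally, $S^\gamma$ is a symmetric monoidal functor, so its Kan extension along $w$ is lax symmetric monoidal and takes values in modules over its value at the unit.)

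\begin{lem}\label{triv}
The unit $S^\gamma \to w^*w_!S^\gamma = w^*\MSpin_K$ extends to an equivalence
\[S^\gamma \wedge \MSpin \longrightarrow w^*\MSpin_K\]
of local systems of $\MSpin$-modules over $BO$.
\end{lem}

\begin{proof}
Over $v \in BO$ this is the map of Thom spectra induced by the translation $c \mapsto v \oplus c$ from $\BSpin$ to the homotopy fibre of $w$ over $w(v)$. That translation is an equivalence.
\end{proof}

\begin{defi}
For an $\MSpin$-module $N$ put
\[N_K = \MSpin_K \wedge_{\MSpin} N \in \Sp_K \qquad\text{and}\qquad N_*(X;\zeta) = \pi_*\Theta(\zeta^*N_K).\]
A module map $f \colon N \to N'$ induces a map $f_K \colon N_K \to N'_K$.
\end{defi}

The functor $N \mapsto N_K$ preserves fibre sequences and colimits, and it commutes with localisation. The fibre of $N_K$ over the base point is $N$. For a spectrum $Y$ we have $(\MSpin \wedge Y)_K = \MSpin_K \wedge Y$.

The orientation $\alpha \colon \MSpin \to ko$ is a map of $E_\infty$-rings by \cite{Jo}. Its fibre $\Mhat$ is therefore an $\MSpin$-module, and twisting gives a fibre sequence
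\begin{equation}\label{fibseq}
\Mhat_K \xrightarrow{\ \iota_K\ } \MSpin_K \xrightarrow{\ \alpha_K\ } ko_K.
\end{equation}

\begin{rem}
These objects agree with the operator theoretic ones of \cite{HJ}. There $\MSpin_K$ is also the fibrewise Thom spectrum of $w$ \cite[Observation 3.3.5]{HJ}, and the orientation maps it linearly over $\alpha$ to a parametrised $KO$-module. The induced map from $\MSpin_K \wedge_{\MSpin} KO$ to that module is an equivalence on fibres, and one can then pass to fibrewise connective covers. See \cite[Appendix C]{HJ} and \cite{HS} for more refined comparisons.
\end{rem}

\subsection{From cobordism to curvature.}

By base change $\Theta(\zeta^*\MSpin_K)$ is the Thom spectrum of $\gamma$ over the homotopy pullback $X \times_K BO$. The Pontryagin-Thom construction thus identifies $\MSpin_n(X;\zeta)$ with the cobordism group $\Om_n(X;\zeta)$ of closed $n$-manifolds $M$ equipped with a map $f \colon M \to X$ and a homotopy $w \circ \nu_M \simeq \zeta \circ f$. Here $\nu_M$ classifies the stable normal bundle.

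Let $\Omega_n^+(X;\zeta)$ consist of the classes with a representative, possibly disconnected or empty, that admits a metric of positive scalar curvature. This is a subgroup, because the negative of a class is represented by the same underlying manifold. We put $ko_n^+(X;\zeta) = \alpha_K(\Omega_n^+(X;\zeta))$, and drop $\zeta$ from the notation if it is constant.

Let $M$ be connected and almost spin, and let $f \colon M \to B\pi$ classify its universal cover. Then $w \circ \nu_M \simeq u \circ f$ for some $u \colon B\pi \to K$, which is unique up to homotopy. One calls $(\pi,u)$ the normal $1$-type of $M$. A choice of homotopy gives a class $[M] \in \Om_n(B\pi;u)$, and everything below holds for each such choice. Since $\BSpin$ is $3$-connected, the structure map $M \to B\pi \times_K BO$ is a $2$-equivalence. The cobordism theorem therefore takes the following form, see \cite[Theorem 2.1.4, Corollary 3.3.8 and Appendix B]{HJ}.

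\begin{thm}\label{bordism}
A closed, connected, almost spin manifold $M$ of dimension $n \geq 5$ with normal $1$-type $(\pi,u)$ admits a metric of positive scalar curvature if and only if $[M] \in \Omega_n^+(B\pi;u)$.
\end{thm}

\begin{rem}\label{nonbundle}
Suppose that $\zeta \simeq w \circ V$ for some $V \colon X \to BO$. Then Lemma \ref{triv} identifies $N_*(X;\zeta)$ with the untwisted $N$-homology of the Thom spectrum $X^V$. In this case every map of spectra between $\MSpin$-modules acts on the twisted groups, and the difficulty addressed in this paper does not arise.

However, $w_2^2$ is the reduction of the integral class $p_1$, whereas $H^4(K(\Z/2,2);\Z) = 0$. So no $V$ exists over a finite $5$-skeleton of $K(\Z/2,2)$. By the finite version of the Kan-Thurston theorem \cite{Mau}, the same happens over some finite aspherical complex. For more on such twists see \cite{DY}.
\end{rem}

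\section{Sections of twisted module maps}

We show that a module map into $\Mhat$ which has a section as a map of spectra still has one after twisting, both at $2$ and away from $2$. In each case the reason is that $\Mhat_K$ is a retract of an object whose maps into $N_K$ do not depend on the module structure of $N$.

\subsection{The Thom isomorphism.}

The following is a standard form of the Thom isomorphism, compare \cite{ABGHR} and \cite[Section 4]{HJ}. We include the proof because its naturality is essential.

\begin{prop}\label{thom}
For every spectrum $Y$ and every $\MSpin$-module $N$ there is an isomorphism
\[\Phi \colon [\MSpin_K \wedge Y, N_K]_K \longrightarrow [BO_+ \wedge Y, N]\]
such that $\Phi(f_K \circ g) = f \circ \Phi(g)$ for every module map $f \colon N \to N'$.

For $Y = \Sph$, the fibre of $g$ over the base point corresponds to the restriction of $\Phi(g)$ to $\BSpin$ under the usual Thom isomorphism $[\MSpin,N] \cong N^0(\BSpin)$.
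\end{prop}

\begin{proof}
Smashing the equivalence of Lemma \ref{triv} with $N$ over $\MSpin$ gives an equivalence $S^\gamma \wedge N \simeq w^*N_K$ which is natural in the module $N$. In other words, it identifies $w^*f_K$ with $\id \wedge f$. We define $\Phi$ as the composite
\begin{align*}
[\MSpin_K \wedge Y, N_K]_K &\cong [w_!(S^\gamma \wedge Y), N_K]_K && \text{(projection formula)}\\
&\cong [S^\gamma \wedge Y, w^*N_K]_{BO} && \text{(adjunction)}\\
&\cong [S^\gamma \wedge Y, S^\gamma \wedge N]_{BO} && \text{(Lemma \ref{triv})}\\
&\cong [Y,N]_{BO} && \text{(invertibility of $S^\gamma$)}\\
&\cong [BO_+ \wedge Y, N] && \text{(by \eqref{const}).}
\end{align*}
Each step is natural in $N$, which gives the formula.

By base change, passing to the fibre over the base point replaces $w$ by $\BSpin \to *$ throughout. The equivalence of Lemma \ref{triv} then becomes the tautological $\MSpin$-orientation of $\gamma$ over $\BSpin$, so the chain of isomorphisms becomes the usual Thom isomorphism.
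\end{proof}

\begin{cor}\label{lift}
Let $f \colon N \to N'$ be a map of $\MSpin$-modules which has a section as a map of spectra. If $E \in \Sp_K$ is a retract of $\MSpin_K \wedge Y$ for some spectrum $Y$, then every map $E \to N'_K$ lifts along $f_K$ up to homotopy.
\end{cor}

\begin{proof}
Choose a map of spectra $s \colon N' \to N$ with $f \circ s \simeq \id$. Choose also maps $j \colon E \to \MSpin_K \wedge Y$ and $r \colon \MSpin_K \wedge Y \to E$ with $r \circ j \simeq \id$. Given $g \colon E \to N'_K$, put
\[h = \Phi^{-1}\big(s \circ \Phi(g \circ r)\big) \colon \MSpin_K \wedge Y \longrightarrow N_K.\]
By Proposition \ref{thom} we have
\[\Phi(f_K \circ h) = f \circ s \circ \Phi(g \circ r) = \Phi(g \circ r).\]
Hence $f_K \circ h \simeq g \circ r$, and $h \circ j$ is a lift of $g$.
\end{proof}

Note that the naturality of $\Phi$ was applied only to $f$, and never to $s$.

\subsection{The twisted Anderson-Brown-Peterson splitting.}

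We need the main theorem of Hebestreit and Joachim in the following form \cite[Corollary 5.2.4]{HJ}. For convenience we recall how they deduce it from the classical splitting.

\begin{thm}[Hebestreit-Joachim]\label{abp}
There are an $\MSpin$-module $P$ and a map $\theta \colon \MSpin_K \to P_K$ in $\Sp_K$ such that
\[(\alpha_K,\theta) \colon \MSpin_K \longrightarrow ko_K \times P_K\]
is a $2$-local equivalence.
\end{thm}

\begin{proof}
Anderson, Brown and Peterson \cite{ABP} construct a $2$-local equivalence of spectra
\[(\alpha,\theta_0) \colon \MSpin \longrightarrow ko \times P, \qquad P = \prod_{J} ko\langle n_J\rangle \times \prod_i \Sigma^{n_i}H\Z/2,\]
where $J$ runs through the non-empty partitions with no part equal to $1$. Each factor of $P$ is an $\MSpin$-module via $\alpha$.

Under the Thom isomorphism the components of $\theta_0$ correspond to restrictions of classes in $ko\langle n_J\rangle^0(BSO)$, which lift the $KO$-Pontryagin classes, and to classes in $H^*(\BSpin;\Z/2)$. The former extend over $BO$ because $BSO$ is a retract of $BO$. The latter extend because they are polynomials in the Stiefel-Whitney classes.

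We obtain a class in $P^0(BO)$, and by Proposition \ref{thom} a map $\theta$ whose fibre over the base point is $\theta_0$. Since $K$ is connected, $(\alpha_K,\theta)$ is a $2$-local equivalence on every fibre.
\end{proof}

\begin{cor}\label{retract}
After localisation at $2$ the map $\iota_K$ has a retraction. In particular $(\Mhat_K)_{(2)}$ is a retract of $\MSpin_K \wedge \Sph_{(2)}$.
\end{cor}

\begin{proof}
Localise at $2$. The equivalence $(\alpha_K,\theta)$ is a map over $ko_K$, so it induces an equivalence $\theta \circ \iota_K \colon \Mhat_K \to P_K$ between the fibres of the two maps to $ko_K$. Then $(\theta \circ \iota_K)^{-1} \circ \theta$ is a retraction.
\end{proof}

\subsection{Inverting $2$.}

Let $i \colon * \to K$ be the base point. Away from $2$ the objects in the image of $i_!$ take over the role of $\MSpin_K$.

\begin{lem}\label{counit}
After inverting $2$, the counit $i_!i^*E \to E$ has a section which is natural in $E \in \Sp_K$.
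\end{lem}

\begin{proof}
By the projection formula this counit is obtained by smashing the counit $i_!\Sph \to \Sph$ with $E$. So it suffices to find a section of the latter. Factor $i$ as
\[* \xrightarrow{\ e\ } K(\Z/2,2) \xrightarrow{\ c\ } K,\]
where $c$ is the universal covering, which has two sheets.

On each fibre the counit $e_!\Sph \to \Sph$ is the collapse map $\Sigma^\infty_+\mathbb RP^\infty \to \Sph$, so it is an equivalence after inverting $2$. The transfer of $c$ is a map $\Sph \to c_!\Sph$ in $\Sp_K$ whose composite with the counit $c_!\Sph \to \Sph$ has degree $2$ on each fibre. This composite also becomes an equivalence. Hence $i_!\Sph = c_!e_!\Sph \to c_!\Sph \to \Sph$ acquires a section.
\end{proof}

\begin{cor}\label{fibre}
Let $q \colon X' \to X$ be the homotopy fibre of $\zeta \colon X \to K$. For every $\MSpin$-module $N$ the map
\[q_* \colon N_*(X')\half \longrightarrow N_*(X;\zeta)\half\]
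has a section $\sigma$ which is natural in $N$.
\end{cor}

\begin{proof}
By base change $\Theta(\zeta^*i_!i^*N_K) \simeq X'_+ \wedge N$, and the counit induces $q_*$. Now apply Lemma \ref{counit}.
\end{proof}

For $N = \MSpin$ the map $q_*$ regards a spin manifold in $X'$ as a cycle for $(X,\zeta)$. It does not change the underlying manifold, so it sends $\Omega_n^+(X')$ into $\Omega_n^+(X;\zeta)$.

\subsection{Twisting preserves the existence of sections.}

\begin{thm}\label{descent}
Let $f \colon N \to \Mhat$ be a map of $\MSpin$-modules, and let $\Lambda$ be $\Z_{(2)}$ or $\Z\half$. If the localisation $f_\Lambda$ has a section as a map of spectra, then $(f_K)_\Lambda$ has a section in $\Sp_K$.
\end{thm}

\begin{proof}
Put $E = (\Mhat_K)_\Lambda = (\Mhat_\Lambda)_K$. We have to lift the identity of $E$ along $(f_\Lambda)_K$.

For $\Lambda = \Z_{(2)}$ the object $E$ is a retract of $\MSpin_K \wedge \Sph_{(2)}$ by Corollary \ref{retract}. So Corollary \ref{lift}, applied to $f_\Lambda$, provides the lift.

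For $\Lambda = \Z\half$, a section of $f_\Lambda = i^*(f_\Lambda)_K$ is adjoint to a lift of the counit $i_!i^*E \to E$ along $(f_\Lambda)_K$. Precompose this lift with the section from Lemma \ref{counit}.
\end{proof}

\section{The twisted transfer and Stolz' conjecture}

We now recall the transfer and the theorems of Stolz and F\"uhring, and combine them with the results of the previous section.

\subsection{The transfer.}

The group $G = PSp(3)$ acts on $\HP$ by isometries of the standard metric, which has positive scalar curvature. The vertical tangent bundle of
\[\mathcal E = EG \times_G \HP \longrightarrow BG\]
has a spin structure, and the Pontryagin-Thom construction for this bundle gives a map $\tau \colon \Sigma^8BG_+ \to \MSpin$. The composite $\alpha \circ \tau$ is null by the index theorem for families. For these facts see \cite[Sections 1 and 2]{St92} or \cite[Section 7.1]{HJ}.

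Choose a lift of $\tau$ to $\Mhat$. Extending $\tau$ and this lift linearly gives maps of $\MSpin$-modules
\[t \colon \MSpin \wedge \Sigma^8BG_+ \longrightarrow \MSpin \qquad\text{and}\qquad \hat t \colon \MSpin \wedge \Sigma^8BG_+ \longrightarrow \Mhat\]
with $\iota \circ \hat t \simeq t$.

\begin{thm}[Stolz]\label{stolz}
After localisation at $2$ the map $\hat t$ has a section as a map of spectra.
\end{thm}

This is the combination of \cite[Proposition 1.3]{St92} and \cite[Proposition 8.3]{St94}. See also \cite[Section 7]{HJ}, and Remark 7.2.6 there for a step in the proof that was later supplied by Hebestreit.

The map $t_K$ is the twisted transfer of \cite[Section 7.1]{HJ}. As explained there, the induced homomorphism
\[T \colon \Om_{n-8}(X \times BG;\zeta \circ \mathrm{pr}_1) \longrightarrow \Om_n(X;\zeta)\]
sends a cycle $(f,g) \colon B \to X \times BG$ to the total space $g^*\mathcal E$, mapped to $X$ through $B$. Choose a metric on $B$ and a connection on the principal $G$-bundle classified by $g$. Shrinking the fibres of the resulting Riemannian submersion produces a metric of positive scalar curvature on $g^*\mathcal E$. Therefore
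\begin{equation}\label{Tpos}
\im T \subseteq \Omega_n^+(X;\zeta).
\end{equation}

\subsection{Splitting the transfer.}

\begin{thm}\label{split}
After localisation at $2$ the map
\[\hat t_K \colon \MSpin_K \wedge \Sigma^8BG_+ \longrightarrow \Mhat_K\]
has a section in $\Sp_K$. The same holds for every other lift of $t_K$ along $\iota_K$.
\end{thm}

\begin{proof}
By Theorem \ref{stolz} the module map $\hat t$ satisfies the hypothesis of Theorem \ref{descent} for $\Lambda = \Z_{(2)}$. This proves the first claim. By Corollary \ref{retract} any two lifts of $t_K$ become homotopic after localisation at $2$.
\end{proof}

\begin{cor}\label{exact}
For every $\zeta \colon X \to K$ and every $n$ the sequence
\[\Om_{n-8}(X \times BG;\zeta \circ \mathrm{pr}_1) \xrightarrow{\ T\ } \Om_n(X;\zeta) \xrightarrow{\ \alpha_K\ } ko_n(X;\zeta) \longrightarrow 0\]
is exact after localisation at $2$. In particular, every class in the kernel of $\alpha_K$ has an odd multiple which is represented by the total space of an $\HP$-bundle with structure group $G$.
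\end{cor}

\begin{proof}
Localise at $2$. Theorem \ref{abp} shows that $\alpha_K$ is onto. By the long exact sequence of \eqref{fibseq} its kernel is the image of $\Mhat_n(X;\zeta)$. Theorem \ref{split} shows that $\hat t_K$ maps onto this last group, and $T$ is induced by $\iota_K \circ \hat t_K$.
\end{proof}

\begin{rem}
A section in $\Sp_K$ commutes with all stable operations on the mod $2$ cohomology of parametrised spectra. So $\hat t_K^*$ is split injective over the twisted Steenrod algebra, as was hoped for in \cite[Section 7.2]{HJ}. This does not conflict with \cite[Theorem 7.2.5]{HJ}, which rules out a particular description of a module of primitives. We make no use of such a description.
\end{rem}

\subsection{The proof of the conjecture.}

Away from $2$ we use the following result \cite[Theorem 1.3]{Fu}.

\begin{thm}[F\"uhring]\label{fuehring}
For every space $X$ the kernel of $\alpha \colon \Om_n(X)\half \to ko_n(X)\half$ is contained in $\Omega_n^+(X)\half$.
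\end{thm}

F\"uhring states the theorem for classifying spaces of groups, and his proof treats arbitrary spaces. The stated case is all that enters into Theorem \ref{main}. Indeed, each component of the homotopy fibre of $u \colon B\pi \to K$ is the classifying space of an extension by $\Z/2$ of a subgroup of index at most $2$ in $\pi$.

\begin{thm}\label{kernel}
For every $\zeta \colon X \to K$ and every $n$ we have
\[\ker\big(\alpha_K \colon \Om_n(X;\zeta) \to ko_n(X;\zeta)\big) \subseteq \Omega_n^+(X;\zeta).\]
\end{thm}

\begin{proof}
Let $x$ lie in the kernel. By Corollary \ref{exact} and \eqref{Tpos} there is an odd integer $m$ with $mx \in \Omega_n^+(X;\zeta)$.

Now let $q \colon X' \to X$ and $\sigma$ be as in Corollary \ref{fibre}. Since $\sigma$ is natural for the module map $\alpha$, we have
\[\alpha(\sigma(x)) = \sigma(\alpha_K(x)) = 0 \in ko_n(X')\half.\]
Theorem \ref{fuehring} gives $\sigma(x) \in \Omega_n^+(X')\half$. Hence the image of $x$ in $\Om_n(X;\zeta)\half$, which equals $q_*\sigma(x)$, lies in $\Omega_n^+(X;\zeta)\half$. This means that $2^kx \in \Omega_n^+(X;\zeta)$ for some $k$.

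As $m$ and $2^k$ are coprime and $\Omega_n^+(X;\zeta)$ is a subgroup, it contains $x$.
\end{proof}

\begin{thm}[Stolz' conjecture]\label{main}
Let $M$ be a closed, connected, smooth, almost spin manifold of dimension $n \geq 5$ with normal $1$-type $(\pi,u)$. Then $M$ admits a metric of positive scalar curvature if and only if
\[\alpha_K[M] \in ko_n^+(B\pi;u).\]
In particular, it admits one if $\alpha_K[M] = 0$.
\end{thm}

\begin{proof}
The condition is necessary by definition. Conversely, suppose that $\alpha_K[M] = \alpha_K(y)$ with $y \in \Omega_n^+(B\pi;u)$. Theorem \ref{kernel} shows that $[M] - y \in \Omega_n^+(B\pi;u)$. Hence $[M] \in \Omega_n^+(B\pi;u)$, and Theorem \ref{bordism} applies.
\end{proof}

\section{Consequences for periodic $K$-theory}

Theorem \ref{descent} can be applied to other maps than the transfer. We use it here to carry two further theorems over to the twisted setting, and then turn to the Gromov-Lawson-Rosenberg conjecture.

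\subsection{A geometric description of twisted $KO$-homology.}

Let $\mathfrak a$ be the kernel of the surjection $\alpha \colon \Om_* \to ko_*$, and let $b \in \Om_8$ be a class mapping to the Bott element. Then $KO_* = (\Om_*/\mathfrak a)[b^{-1}]$. Moreover $KO \simeq ko[b^{-1}]$ as $\MSpin$-modules, so that $KO_*(X;\zeta) = ko_*(X;\zeta)[b^{-1}]$.

We use two untwisted results. Hopkins and Hovey \cite{HH} proved that $\alpha$ induces an isomorphism
\begin{equation}\label{hh}
\big(\MSpin_*(Z)/\mathfrak a \cdot \MSpin_*(Z)\big)[b^{-1}] \cong KO_*(Z)
\end{equation}
for every spectrum $Z$. Kreck and Stolz \cite{KS} proved that $\mathfrak a$ is integrally the image of $T \colon \Om_{*-8}(BG) \to \Om_*$.

The next lemma says that the twisted kernel is generated by the untwisted one. It requires no localisation.

\begin{lem}\label{generate}
Let $\zeta \colon X \to K$ and put $L = \Theta(\zeta^*\MSpin_K)$. The kernel of $\alpha_K$ on $\Om_n(X;\zeta) = \pi_nL$ is the image of $\pi_n(L \wedge \Mhat)$ under
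\[L \wedge \Mhat \xrightarrow{\ \id \wedge \iota\ } L \wedge \MSpin \longrightarrow L.\]
\end{lem}

\begin{proof}
The action $\mu \colon \MSpin \wedge \Mhat \to \Mhat$ is a module map out of a free module. The unit of $\MSpin$ provides a section of it as a map of spectra. By Theorem \ref{descent} the induced map
\[\pi_n(L \wedge \Mhat) \longrightarrow \Mhat_n(X;\zeta)\]
is onto after localising at $2$ and after inverting $2$. Hence it is onto, and the claim follows from \eqref{fibseq}.
\end{proof}

\begin{thm}\label{periodic}
For every $\zeta \colon X \to K$ the maps
\[\frac{\Om_*(X;\zeta)}{\mathfrak a \cdot \Om_*(X;\zeta)}[b^{-1}] \longrightarrow \frac{\Om_*(X;\zeta)}{\im T}[b^{-1}] \xrightarrow{\ \alpha_K\ } KO_*(X;\zeta)\]
are isomorphisms.
\end{thm}

That the composite is an isomorphism is the twisted Hopkins-Hovey theorem. It was announced in the introduction of \cite{HJ} as forthcoming work of Baum, Joachim, Khorami and Schick, and we claim no priority for it.

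\begin{proof}
The theorem of Kreck and Stolz gives $\mathfrak a \cdot \Om_*(X;\zeta) \subseteq \im T$, so the first map is defined and onto. The second is defined because $\alpha_K \circ t_K$ is null. It remains to show that the composite is bijective.

It is onto after localising at $2$ by Theorem \ref{abp}. It is onto after inverting $2$ by Corollary \ref{fibre} and \eqref{hh} for $Z = X'_+$. So it is onto.

For injectivity let $x \in \Om_n(X;\zeta)$ vanish in $KO_n(X;\zeta)$. After multiplying by a power of $b$ we may assume that it vanishes in $ko_n(X;\zeta)$. By Lemma \ref{generate} it then comes from $\pi_n(L \wedge \Mhat)$. Hence it comes from a class $z \in \pi_n(L \wedge Y)$ for some finite spectrum $Y$ with a map to $\Mhat$. Let $y \in \MSpin^0(Y)$ be the composite of this map with $\iota$.

The slant product with $z$ is an $\Om_*$-linear map
\[\MSpin^{-*}(Y) \longrightarrow \pi_{n+*}L\]
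which sends $y$ to $x$. We have $\alpha(y) = 0$, so \eqref{hh} for the Spanier-Whitehead dual of $Y$ gives $b^ky \in \mathfrak a \cdot \MSpin^*(Y)$ for some $k$. Taking the slant product yields $b^kx \in \mathfrak a \cdot \Om_*(X;\zeta)$, as required.
\end{proof}

\subsection{The Gromov-Lawson-Rosenberg conjecture.}

In a range of dimensions, vanishing in the periodic theory already suffices for the existence of a metric. For spin manifolds this argument is due to Joachim and Schick \cite[Theorem 2.1]{JS}.

\begin{cor}\label{range}
Let $M$ be as in Theorem \ref{main}, and suppose that $B\pi$ has a model of dimension at most $n+4$. If $[M]$ vanishes in $KO_n(B\pi;u)$, then $M$ admits a metric of positive scalar curvature.
\end{cor}

\begin{proof}
The cofibre $C$ of $ko \to KO$ has homotopy only in degrees $\leq -4$. In the twisted Atiyah-Hirzebruch spectral sequence, only the homology of $B\pi$ in degrees $\geq n+5$ contributes to $C_{n+1}(B\pi;u)$. This group therefore vanishes, and $ko_n(B\pi;u) \to KO_n(B\pi;u)$ is injective. Now apply Theorem \ref{main}.
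\end{proof}

\begin{rem}
The twisted Rosenberg index of $M$ obstructs positive scalar curvature. It is the image of the class of $M$ in $KO_n(B\pi;u)$ under a twisted assembly map, see \cite[Section 2.3]{HJ}. Whenever this assembly map is injective, Corollary \ref{range} thus proves the Gromov-Lawson-Rosenberg conjecture for almost spin manifolds of normal $1$-type $(\pi,u)$ in all dimensions $n \geq \max(5,\dim B\pi - 4)$. For $\dim B\pi \leq 9$ this is the whole range $n \geq 5$.
\end{rem}

\section{The limits of the splitting}

Two natural strengthenings of Theorem \ref{split} are false, and both fail already without twists. The arguments are elementary and may well be known to experts.

\subsection{Linearity.}

\begin{prop}\label{nolinear}
The map $\hat t$ has no $\MSpin$-linear section after localisation at $2$, or even after rationalisation.
\end{prop}

\begin{proof}
We have $\Om_* \otimes \Q = \Q[x_1,x_2,\dots]$ with $|x_i| = 4i$. The generators can be chosen so that
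\[\pi_*\Mhat \otimes \Q = \mathfrak a \otimes \Q = (x_2,x_3,\dots).\]
The rational homotopy of $\MSpin \wedge \Sigma^8BG_+$ is a free module over this ring. A linear section would therefore make the ideal $\mathfrak a \otimes \Q$ projective. Being graded and bounded below it would then be free. A free ideal in a commutative ring is principal, and $(x_2,x_3,\dots)$ is not.
\end{proof}

\subsection{Odd primes.}

The obstruction at odd primes comes from a product of two Milnor primitives, much as in the work of Johnson and Wilson on $BP\langle n\rangle$-homology \cite{JW}.

\begin{prop}\label{odd}
For every odd prime $p$ there is a finite complex $X$ such that the image of $T$ in $\Om_*(X)_{(p)}$ is strictly smaller than the kernel of $\alpha$. In particular, $\hat t$ has no $p$-local section.
\end{prop}

\begin{proof}
Localise at $p$ and take cohomology with coefficients in $\Z/p$. Suppose that $\im T = \ker\alpha$ for all finite complexes. Every finite spectrum is a retract of a shift of some $\Sigma^\infty X_+$ with $X$ finite, so the equality holds for all finite spectra. By duality, a map from a finite spectrum to $\MSpin$ then factors through $t$ whenever its composite with $\alpha$ is null.

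Let $C_t$ be the cofibre of $t$, and let $e \in H^0(C_t)$ restrict to the Thom class of $\MSpin$. Both the source and the target of $t$ have cohomology only in even degrees. The Milnor primitives $Q_j$ have odd degree. So $Q_3e$ restricts to zero on $\MSpin$ and is the coboundary of a class in $H^*(\MSpin \wedge \Sigma^8BG_+)$. That class is annihilated by $Q_2$ for degree reasons, whence
\[Q_2Q_3e = 0.\]

On the other hand, the bottom summand of $ko_{(p)}$ is the Adams summand, whose cohomology is $\mathcal A/\mathcal A(Q_0,Q_1)$. Hence $Q_2Q_3\kappa \neq 0$ for the generator $\kappa \in H^0(ko)$.

As $\Mhat$ is of finite type, we can choose a map $Y \to \Mhat$ from a finite spectrum whose connectivity exceeds the degree of $Q_2Q_3$. Let $C$ be the cofibre of $Y \to \MSpin$. The induced map $C \to ko$ is at least as connected, so $Q_2Q_3$ is non-zero on $H^0(C) \cong \Z/p$.

By assumption $Y \to \MSpin$ factors through $t$. Thus $\MSpin \to C_t$ extends to a map $C \to C_t$, which pulls $e$ back to a generator of $H^0(C)$. This contradicts $Q_2Q_3e = 0$.
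\end{proof}

Thus $2$ is the only prime at which the twisted transfer splits, although the inclusion of Theorem \ref{kernel} holds integrally.

\end{document}
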